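\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Non-archimedean Kobayashi hyperbolicity]{Non-archimedean Kobayashi hyperbolicity of varieties of general type}
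\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix an algebraically closed field $K$ which is complete for a non-trivial non-archimedean absolute value and has residue characteristic zero. A projective variety over $K$ is called Kobayashi hyperbolic if Cherry's semi-distance, defined by chains of analytic discs, separates its points. Using Witt jet differentials at a large auxiliary prime and a zero estimate on balls of Witt vectors, we prove a Schwarz lemma for discs in any projective variety of general type over $K$. We show that such a variety is Kobayashi hyperbolic modulo a proper closed subset, and that it is Kobayashi hyperbolic if all its subvarieties are of general type. These are the analogues over $K$ of two conjectures of Lang.
\end{abstract}

\maketitle

\section{Introduction}

Lang \cite{Lan86} conjectured that a complex projective variety of general type is Kobayashi hyperbolic modulo a proper closed subset, and that it is Kobayashi hyperbolic if all its subvarieties are of general type. The corresponding statement about algebraic subvarieties was recently proved by OpenAI \cite{OAI26}. The one about entire curves was then proved for surfaces by Guo, Hou and Xie \cite{GHXa}, and is open in higher dimension. In this paper we prove the analogues of both conjectures of Lang, in every dimension, over non-archimedean fields of residue characteristic zero.

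Throughout, $K$ is algebraically closed, complete for a non-trivial non-archimedean absolute value, and of residue characteristic zero. Its valuation ring is $K^\circ$. An integral projective variety is of general type if a resolution of it is, and points count as such. A \emph{disc} in $X$ is an analytic map from the closed unit disc $\DD$ to $X^{\an}$.

\begin{defi}[Cherry \cite{Che96}]
For $x,y\in X(K)$, let $d_X(x,y)\in[0,\infty]$ be the infimum of $\sum_i|a_i-b_i|$ over all discs $f_1,\dots,f_l$ in $X$ and points $a_i,b_i\in\DD(K)$ with $f_1(a_1)=x$, $f_i(b_i)=f_{i+1}(a_{i+1})$ and $f_l(b_l)=y$. We call $X$ \emph{Kobayashi hyperbolic modulo $Z$} if $d_X(x,y)>0$ whenever $x\notin Z$ and $y\ne x$. If $Z$ is empty, we call $X$ \emph{Kobayashi hyperbolic}.
\end{defi}

Give vectors the maximum norm, and let $\|x,y\|=|x\wedge y|/(|x||y|)$ be the chordal distance on $\PP^N(K)$. A disc $f$ in $\PP^N$ is given by a vector $g\in K\langle z\rangle^{N+1}$ without zeros. We define the Nevanlinna characteristic of $f$ with centre $a\in\DD(K)$, and the Weil function of a form $h$, by
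\[
T(f,a)=\log\frac{\sup_{\DD}|g|}{|g(a)|},\qquad \lambda_h(x)=-\log\frac{|h(x)|}{|x|^{\deg h}}.
\]
Since $|g(a)\wedge g(b)|\le|g(a)-g(b)|\,|g(b)|$, we have
\begin{equation}\label{lip}
\|f(a),f(b)\|\le e^{T(f,a)}|a-b|.
\end{equation}
Our main result is the following Schwarz lemma.

\begin{thmx}\label{A}
Let $X\subset\PP^N_K$ be an integral projective variety of general type. There is a form $h$ over $K^\circ$, not vanishing identically on $X$, such that every disc $f$ in $X$ satisfies
\[
T(f,0)\le\lambda_h(f(0)).
\]
In particular, $X$ is Kobayashi hyperbolic modulo $X\cap\{h=0\}$.
\end{thmx}

Over $\mathbb C$, one would remove the exceptional set by applying Brody's lemma. That argument is not available over $K$, where a bound on derivatives gives no compactness: consider the maps $z\mapsto[1:z:z^j]$. Instead, we prove the Schwarz lemma also for discs which are merely close to a variety of general type (Theorem~\ref{main}). This gives the second conjecture in a uniform form.

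\begin{thmx}\label{B}
Let $X\subset\PP^N_K$ be a projective variety all of whose integral subvarieties are of general type. There is a constant $C$ such that $T(f,0)\le C$ for every disc $f$ in $X$. Consequently:
\begin{itemize}
\item[(i)] $d_X(x,y)\ge e^{-C}\|x,y\|$, so $X$ is Kobayashi hyperbolic;
\item[(ii)] every sequence of analytic maps from the open Berkovich unit disc to $X^{\an}$ has a subsequence converging pointwise to a continuous map.
\end{itemize}
\end{thmx}

No assumption is made on the singularities or the reduction of $X$. By a theorem of Ein \cite{Ein}, Theorem~\ref{B} applies for instance to a hypersurface of degree at least $2N$ in $\PP^N$, $N\ge3$, whose coefficients are algebraically independent over $\mathbb Q$.

Cherry \cite{Che96} proved that abelian varieties and curves of positive genus are Kobayashi hyperbolic. Rodr\'iguez V\'azquez \cite{RV20} characterized hyperbolicity by bounds on derivatives and studied normal families of maps to curves. Work on the weaker property of having no entire curves includes \cite{CR04}, which assumes a supply of differentials, \cite{JV21}, which treats constant varieties, and \cite{Mor20}, which treats surfaces of irregularity one. To our knowledge, Theorems~\ref{A} and~\ref{B} were open already for surfaces.

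Ordinary jet differentials can have a base locus which dominates the variety \cite{DR15}. We therefore use jets in the direction of a large auxiliary prime, unrelated to the absolute value of $K$. These are recalled in Section~\ref{s:witt}. In Section~\ref{s:zero} we show that a polynomial in Witt components can be small on a ball only near one hypersurface, whose degree is bounded independently of the prime. In Section~\ref{s:formal} we combine this with the maximum principle to treat discs over $k((t))$. Section~\ref{s:K} passes to $K$ and proves the two theorems.

The jet spaces in question are due to Greenberg \cite{Gre61} and Buium \cite{Bui96}. The idea of applying Demailly's averaging argument \cite{Dem11,Cad26} to them, in order to control curves on varieties of general type, is due to OpenAI \cite[\S\S13--14]{OAI26}. So is the non-density of rational curves, which Theorem~\ref{A} recovers. We know that preprint through the accounts in \cite{GHXa} and \cite[\S1.4]{GHXb}, and we use no statement from it. We claim no novelty for Proposition~\ref{siegel}, or for the fact that Witt jets admit a zero estimate. The contribution of this paper is the valuative argument which handles discs, including discs near a singular subvariety.

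The proof needs the absolute value to be trivial on $\mathbb Q$, and it leaves the following open.

\begin{ques}
Do Theorems~\ref{A} and~\ref{B} hold over $\mathbb C_p$?
\end{ques}

\section{Recollections on Witt jets}\label{s:witt}

We write valuations additively as $v=-\log|\cdot|$. The valuation of a vector is the minimum over its coordinates, and $(g)$ is the ideal generated by the coordinates of $g$.

\subsection{Witt vectors}
Let $\kappa=\overline{\mathbb F}_p$ and $s\ge1$. For a $\kappa$-algebra $A$, let $\WW(A)$ be the $W(\kappa)$-algebra of Witt vectors $x=(x_0,\dots,x_s)$, and put $\bar x=x_0$. Let $[a]_j$ be the vector with $a$ in position $j$ and zeros elsewhere, and put $[a]=[a]_0$. Then
\[
x=\sum_j[x_j]_j,\qquad [a]_i\,[b]_j=[a^{p^j}b^{p^i}]_{i+j}.
\]
The $j$-th component of $x\pm y$ is homogeneous of degree $p^j$ when $x_i$ and $y_i$ are given degree $p^i$. We use two consequences.

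First, the kernel of $x\mapsto\bar x$ has vanishing $(s+1)$-st power. Expanding $(x-[\bar x])^{s+1}=0$ shows that
\begin{equation}\label{divides}
x\ \text{ divides }\ [\bar x]^{s+1}.
\end{equation}
Second, if $v$ is a valuation on a domain $A$ and $\theta\ge0$, then
\begin{equation}\label{subring}
\{x\in\WW(A):\ v(x_j)\ge-jp^j\theta\text{ for all }j\}\quad\text{is a $W(\kappa)$-subalgebra.}
\end{equation}

Let $V$ be smooth of relative dimension $n$ over $W(\kappa)$. The functor $A\mapsto V(\WW(A))$ is represented by a $\kappa$-scheme $J$. Over an affine open $U$ with \'etale coordinates $y_1,\dots,y_n$, its coordinate ring is $\cO(U_\kappa)[y_{ij}]$, where $y_{ij}$ ($1\le j\le s$) is the $j$-th component of $y_i$. Give $y_{ij}$ the \emph{weight} $jp^j$.

\begin{lem}\label{weights}
The polynomials of weight at most $m$ form a vector bundle $E_m$ on $V_\kappa$. It has a filtration with quotients $\bigotimes_{j=1}^s\mathrm{Sym}^{a_j}(\mathrm{Frob}^{j*}\Omega_{V_\kappa})$, where $\sum_j jp^ja_j\le m$.
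\end{lem}

\begin{proof}
Apply \eqref{subring} with $\theta=1$ and $v$ equal to minus the weight. The resulting subalgebra contains the $y_i$ and is a nilpotent extension of $\cO(U_\kappa)$. By \'etaleness it contains the value of every $\phi\in\cO(U)$ at the universal point. Thus the component $\phi_j$ has weight at most $jp^j$. Taylor's formula in Witt vectors of length $j+1$ gives
\[
\phi_j=\sum_i(\partial\bar\phi/\partial y_i)^{p^j}y_{ij}+(\text{a polynomial in the $y_{il}$ with $l<j$}).
\]
Now filter lexicographically by $(a_s,\dots,a_1)$, where $a_j$ is the degree in $y_{1j},\dots,y_{nj}$.
\end{proof}

\subsection{Negatively twisted sections}
For the rest of this section, $k$ is an algebraically closed field of characteristic zero, and $V\subset\PP^N_k$ is a smooth projective variety of general type and dimension $n\ge1$. We spread out $V$, and the finitely many auxiliary objects chosen below, over a finitely generated subring $R_0\subset k$. After localizing $R_0$, their stated properties hold on all geometric fibres. A \emph{specialization} is a homomorphism $R_0\to W(\kappa)$ for some prime $p$.

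\begin{prop}[cf.\ {\cite{Dem11}, \cite[\S13]{OAI26}}]\label{siegel}
There are $s$ and $c_0$ with the following property. For every specialization there are integers $m,M\ge1$ with $m\le c_0M$ and a nonzero section $P\in H^0(V_\kappa,E_m\otimes\cO(-M))$.
\end{prop}

\begin{proof}
Resolving a rational section of the flag bundle, choose a birational morphism $\mu:V'\to V$, with $V'$ smooth and projective, such that $\mu^*\Omega_V$ has a filtration with line bundle quotients $\cL_1,\dots,\cL_n$. Their sum is big. Hence $a\sum\cL_i\sim H+\mu^*\cO(1)+E$ for some integer $a\ge1$, with $H$ ample and $E$ effective.

There is a constant $c_1$, the same on all fibres, such that for $M\ge1$ and $b\in\mathbb Z^n$,
\begin{equation}\label{cont}
\Big|h^q\Big(MH+\sum b_i\cL_i\Big)-h^q(MH)\Big|\le c_1|b|(M+|b|)^{n-1}
\end{equation}
(cf.\ \cite{Kur06}). Indeed, write $H$ and the $\cL_i$ as differences of smooth very ample divisors. Adding one such divisor changes $h^q$ by at most the total dimension of the cohomology of a restriction to that divisor. By the same argument and induction on the dimension, this is $O((M+|b|)^{n-1})$. Only finitely many smooth subvarieties enter the induction, and they spread out over $R_0$.

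By Lemma~\ref{weights}, the bundle $\mu^*(E_m\otimes\cO(-M))\otimes\cO(-ME)$ has a filtration with quotients
\[
MH+\sum_ib_i\cL_i,\qquad b_i=\sum_jp^je_{ij}-aM,
\]
one for each matrix of integers $e_{ij}\ge0$ with $\sum jp^je_{ij}\le m$. As $m\to\infty$, the points $(jp^je_{ij}/m)$ equidistribute in the standard simplex of $\mathbb R^{ns}$. A uniform point of this simplex is $(X_{ij}/\Sigma)$, where $X_0$ and the $X_{ij}$ are independent exponential variables of mean one and $\Sigma$ is their sum. Put
\[
\sigma_s=\sum_{j=1}^s\frac1j,\qquad M=\Big\lfloor\frac{m\,\sigma_s}{a(ns+1)}\Big\rfloor .
\]
The limiting law of $(b_i/M)_i$ does not depend on $p$, and is that of the variables
\[
a\Big(\frac{\sum_jX_{ij}/j}{\sigma_s}\cdot\frac{ns+1}{\Sigma}-1\Big).
\]
These tend to zero in $L^n$ as $s\to\infty$. Indeed, the cumulants of $\sum_j(X_{ij}-1)/j$ stay bounded while $\sigma_s\to\infty$, and $(ns+1)/\Sigma\to1$ in every $L^q$.

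Fix $s$ so large that the limiting mean of $M^{-n}$ times the right side of \eqref{cont} is less than $H^n/(4\,n!)$. For large $m$, the sum of $h^0-h^1$ over the quotients is then positive. Since $h^0-h^1$ is superadditive in exact sequences, the bundle has a nonzero section. Multiply it by the $M$-th power of the equation of $E$ and push it forward to $V_\kappa$.
\end{proof}

\subsection{Newton's method}\label{ss:newton}
Let $\hat V$ be the affine cone of $V$, let $I$ be its ideal, and let $F$ be a column of forms generating $I$. Call a polynomial $\Gamma$ \emph{admissible} if there is a polynomial matrix $\Psi$ with
\[
\Gamma F\equiv dF\cdot\Psi\cdot F\pmod{I^2}.
\]
We also use this notion over $R_0$-algebras. Linear combinations of admissible polynomials are admissible. Splitting the conormal sequence on $\hat V\cap\{x_i\ne0\}$ and clearing denominators shows that $x_0^e,\dots,x_N^e$ are admissible for some $e$.

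Choose coordinates so that the projection $\pi:\hat V\to\Af^{n+1}$ to $x_0,\dots,x_n$ is finite. Let $D(x_0,\dots,x_n)$ be a non-constant form such that $\pi$ is \'etale over $D\neq0$. Over this open set there is a splitting which kills $dx_0,\dots,dx_n$. So, after replacing $D$ by a power, $D$ is admissible with a matrix $\Psi$ whose rows $0,\dots,n$ vanish.

\begin{lem}[Tougeron, Elkik; cf.\ \cite{Elk73}]\label{newton}
Let $\cW$ be an $R_0$-algebra which is complete for an ideal $\fa$. Let $\Gamma$ be admissible and let $g\in\cW^{N+1}$. Suppose that $\gamma=\Gamma(g)$ is not a zero divisor and that $F(g)\equiv0\bmod\gamma^2\fa$. Then there is $g'\equiv g\bmod\gamma\fa$ with $F(g')=0$. If $\Gamma=D$, we may take $\pi g'=\pi g$.
\end{lem}

\begin{proof}
Write $F(g)=\gamma^2a$ and put $g_1=g-\gamma\Psi(g)a$. Admissibility gives $dF(g)\Psi(g)a\equiv\gamma a\bmod\gamma^2(a)^2$. By Taylor's formula, $F(g_1)\equiv0\bmod\gamma^2(a)^2$. Moreover $\Gamma(g_1)\in\gamma(1+\fa)$, so we may iterate.
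\end{proof}

\subsection{From sections to polynomials}
Fix $s$ and $P$ as in Proposition~\ref{siegel}. If $g\in\hat V(\WW(A))$ and $(\bar g)=A$, then $g$ defines a point of $J(A)$, and $\bar g$ trivializes $\cO(-1)$. So $P$ has a value $P(g)\in A$, and
\begin{equation}\label{homog}
P(cg)=\bar c^{\,-M}P(g)\qquad(c\in\WW(A)^\times).
\end{equation}
We measure the \emph{degree} of a polynomial on a product of copies of $\WW$ by giving each $j$-th component the degree $p^j$, for $0\le j\le s$.

\begin{prop}\label{PQ}
There is an integer $C_0\ge1$ such that for every specialization there is a nonzero polynomial $Q$ on $\WW^{n+1}$, of degree at most $C_0M$, with the following property. Let $L\supset\kappa$ be a valued field and let $g\in\hat V(\WW(L^\circ))$ with $\bar g\neq0$. Then
\begin{itemize}
\item[(i)] $v(P(g))\ge-C_0M\,v(\bar g)$;
\item[(ii)] $v(Q(\pi g))\ge v(P(g))$ if $D(\bar g)\ne0$.
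\end{itemize}
\end{prop}

\begin{proof}
We may assume that $L$ is algebraically closed. Put $\theta=v(\bar g)$ and take $c\in L$ of valuation $\theta$. The ring \eqref{subring} is a nilpotent extension of $L^\circ$, and $g/[c]$ is a unimodular vector over it. So it defines a point of a single \'etale chart with values in that ring. This gives $v(P(g/[c]))\ge-m\theta$. By \eqref{homog},
\begin{equation}\label{crude}
v(P(g))\ge-(m+M)\,v(\bar g),
\end{equation}
which proves (i).

Let $\xi\in\WW(L^\circ)^{n+1}$ and $\gamma=D(\xi)$, and suppose $\bar\gamma\ne0$. There are exactly $\deg\pi$ points $g\in\hat V(\WW(L))$ over $\xi$. For each of them $\bar g$ is integral, since $\pi$ is finite, and $v(\bar g)\le v(\bar\gamma)$. We recover $g$ from $(\xi,[\bar g_{n+1}],\dots,[\bar g_N])$ by $s$ iterations of the map $x\mapsto x-\Psi(x)F(x)/\gamma$, as in Lemma~\ref{newton} with $\fa$ the kernel of $\WW(L)\to L$. Hence $\gamma^{c_2}g$ is integral for an integer $c_2$ independent of the specialization. Put $\nu=(c_2+1)(m+M)$. Applying \eqref{crude} to $\gamma^{c_2}g$ and using \eqref{homog}, we find that $\bar\gamma^{\nu}P(g)\in L^\circ$.

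Now define
\[
Q(\xi)=\prod_{\pi g=\xi}D(\bar\xi)^{\nu}P(g).
\]
This is the norm of a nonzero function along a finite \'etale map of integral schemes. So it is a nonzero regular function on $D(\bar\xi)\neq0$. It is integral at integral points of all valued fields, hence it is a polynomial. By \eqref{homog} it is homogeneous of degree at most $\nu\deg D\deg\pi$. Each factor is integral, which gives (ii).
\end{proof}

\section{A zero estimate on balls of Witt vectors}\label{s:zero}

Let $G$ be a product of $r$ additive groups of Witt vectors over $\kappa$, of lengths between $1$ and $s+1$. The $j$-th component $y_{ij}$ of the $i$-th factor has degree $p^j$. Fix an algebraically closed valued field $L\supset\kappa$. A \emph{ball of depth $\rho$} is a set
\[
\cB=\xi+[\varpi]\,G(L^\circ),\qquad \xi\in G(L^\circ),\quad 0\le\rho=v(\varpi)<\infty.
\]
For $Q\in\kappa[G]$ put $v_\cB(Q)=\inf_{x\in\cB}v(Q(x))$. This is the Gauss valuation of the polynomial $w\mapsto Q(\xi+[\varpi]w)$. In particular, $v_\cB$ is a non-negative valuation on $\kappa[G]$.

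\begin{thm}[Zero estimate]\label{zero}
Given $r$, $s$ and $\eps>0$, there are $p_0$ and $d_0$ with the following property. For $p\ge p_0$ and every nonzero $Q\in\kappa[G]$, there is a nonzero $h\in\kappa[y_{10},\dots,y_{r0}]$ of degree at most $d_0$ such that
\[
v_\cB(Q)\le\eps\deg Q\cdot\big(\rho+v(h(\bar\xi))\big)
\]
for every ball $\cB$ with centre $\xi$ and depth $\rho$.
\end{thm}

We eliminate the higher components one at a time, in the spirit of the lemmas of Roth and Dyson. The mechanism is the carry in the addition of Witt vectors. It also underlies Raynaud's theorem that Frobenius does not lift on a curve of genus at least two \cite{Ray83}.

\subsection{Elimination of one component}
Consider the translation invariant derivations
\[
\partial_{ij}Q(y)=\frac{d}{d\eta}\Big|_{\eta=0}Q(y+[\eta]_j),
\]
where $[\eta]_j$ lies in the $i$-th factor. They form a basis of the derivations of $\kappa[G]$, and $\partial_{ij}$ is homogeneous of degree $-p^j$. Since $[\varpi][\eta]_j=[\varpi^{p^j}\eta]_j$, we have the Cauchy estimate
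\begin{equation}\label{cauchy}
v_\cB(\partial_{ij}Q)\ge v_\cB(Q)-p^j\rho .
\end{equation}
A \emph{fractional polynomial} is a formal product of nonzero polynomials with non-negative rational exponents. We extend $\deg$ and $v_\cB$ to these by linearity.

\begin{lem}\label{elim}
Suppose that the first factor of $G$ has the greatest length, say $j+1\ge2$. Let $G'$ be the quotient of $G$ obtained by forgetting $y=y_{1j}$. Let $\delta$ be a rational number with $1/p\le\delta\le1/3$. For every fractional polynomial $Q$ on $G$ there is a fractional polynomial $Q'$ on $G'$ such that, for all balls $\cB$,
\[
\deg Q'\le3\delta^{-2}\deg Q,\qquad v_\cB(Q)\le2\delta\rho\deg Q+v_\cB(Q').
\]
\end{lem}

\begin{proof}
Both assertions are additive in $Q$, so we may assume that $Q$ is an irreducible polynomial. Put $A=\kappa[G']$. If $Q\in A$, take $Q'=Q$. Otherwise $Q$ is an irreducible separable polynomial over $A$, of some degree $e\ge1$, in $Y=y^q$, where $q$ is a power of $p$. Note that $eqp^j\le\deg Q$.

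\emph{Case 1: $e\le1/\delta$.} We claim that $\partial Q\ne0$ for some $\partial=\partial_{il}$ with $p^l\le(\deg Q)/p$. If $q>1$, every $\partial_{il}$ satisfies this bound, and one of them does not kill $Q$ because $Q$ is not a $p$-th power. If $q=1$, put $x=y_{1,j-1}$ and take
\[
\partial=\partial_{1,j-1}=\frac{\partial}{\partial x}-x^{p-1}\frac{\partial}{\partial y}.
\]
The derivation $\partial^p$ sends $y$ to $-(p-1)!=1$ and kills the other coordinates. So $\partial^pQ=\partial Q/\partial y\neq0$, which proves the claim.

In both situations $\partial Q$ is a polynomial in $Y$ of degree at most $e$. It is prime to $Q$, because $\deg\partial Q<\deg Q$. Let $Q'\in A$ be the resultant of $Q$ and $\partial Q$ with respect to $Y$. It is nonzero, has degree at most $2e\deg Q$, and lies in the ideal $(Q,\partial Q)$. By \eqref{cauchy}, $v_\cB(Q')\ge v_\cB(Q)-\rho(\deg Q)/p$.

\emph{Case 2: $e>1/\delta$.} Write $Q=a\prod_{i=1}^e(Y-\alpha_i)$, and let
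\[
\Delta=a^{2e-2}\prod_{i\ne i'}(\alpha_i-\alpha_{i'})\in A .
\]
Then $\Delta\ne0$ and $\deg\Delta\le2e\deg Q$. Parametrize $\cB$ by $w=(w',w_{1j})$. Then $A\subset L[w']$ and $y\in\varpi^{p^j}w_{1j}+L[w']$. Extend the Gauss valuation first to an algebraic closure of $L(w')$, and then by the Gauss rule in $w_{1j}$. This extension $v$ of $v_\cB$ satisfies $v(Y-\alpha_i)\le qp^j\rho$.

Put $u_i=\max(0,v(Y-\alpha_i))$, numbered so that $u_1\ge\dots\ge u_e$. We have
\[
v(\alpha_i-\alpha_{i'})\ge\min(0,v(\alpha_i))+\min(0,v(\alpha_{i'}))+\min(u_i,u_{i'}).
\]
By Gauss's lemma, $v(a)+\sum_i\min(0,v(\alpha_i))\ge0$. Hence $v(\Delta)\ge\sum_{i\ne i'}\min(u_i,u_{i'})$. Let $l=\lceil\delta e\rceil$, so that $l\le2\delta e<e$. Then $v(\Delta)\ge\delta^2e^2u_{l+1}$, and therefore
\[
v_\cB(Q)\le v(a)+lqp^j\rho+eu_{l+1}\le 2\delta\rho\deg Q+v(a)+\frac{v(\Delta)}{\delta^2e}.
\]
So we may take $Q'=a\,\Delta^{1/(\delta^2e)}$.
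\end{proof}

\subsection{Reduction of the degree}
The last step extracts a Frobenius root, as in the theory of test ideals \cite{BMS08}.

\begin{proof}[Proof of Theorem~\ref{zero}]
The projection $G\to G'$ maps a ball onto a ball of the same depth. We apply Lemma~\ref{elim} at most $rs$ times, choosing each $\delta$ small in terms of $\eps$ and the previous ones. For $p\ge p_0(r,s,\eps)$ this gives a fractional polynomial $R$ on $\Af^r$ with
\[
\deg R\le c\deg Q,\qquad v_\cB(Q)\le\tfrac12\eps\rho\deg Q+v_\cB(R),
\]
where $c=c(r,s,\eps)$. Fix an integer $d\ge2rc/\eps$. It suffices to find $h$ of degree at most $d+1$ such that
\begin{equation}\label{root}
v_\cB(R)\le d^{-1}\deg R\cdot\big(r\rho+v(h(\bar\xi))\big).
\end{equation}
If $\deg R=0$ there is nothing to prove. Otherwise, after replacing $R$ by a power, we may assume that it is a polynomial with $dq\le\deg R\le(d+1)q$ for some power $q$ of $p$. Write $R=\sum_\alpha h_\alpha^qy^\alpha$ with $0\le\alpha_i<q$. Choose $\alpha$ of greatest total degree with $h=h_\alpha\ne0$. Then $\deg h\le d+1$, and $h^q$ is the Hasse derivative of $R$ of order $\alpha$. Taylor expansion at $\bar\xi$ gives $v_\cB(R)\le q\,v(h(\bar\xi))+rq\rho$. This implies \eqref{root}.
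\end{proof}

\section{The Schwarz lemma for formal discs}\label{s:formal}

Let $k$ be algebraically closed of characteristic zero. Put $S=k[z][[t]]$ and $v=\operatorname{ord}_t$. An element of $S$, or a vector over $S$, is \emph{primitive} if it is nonzero modulo $t$. A primitive element is not a zero divisor modulo any power of $t$. We write $g(0)$ for the value of $g$ at $z=0$.

\begin{thm}\label{formal}
Let $Y\subset\PP^N_k$ be an integral projective variety of general type and positive dimension. There are a form $h$ over $k$, not vanishing identically on $Y$, and an integer $C$ with the following property. Let $g\in S^{N+1}$ be primitive and let $\theta\ge1$ be an integer. Suppose that $t^\theta\in(g)$ and that the equations of $Y$ vanish at $g$ modulo $t^{C\theta}$. Then
\[
v(g(0))\le\lambda_h(g(0)).
\]
\end{thm}

Such a $g$ need not be close to a disc in a resolution of $Y$. For this reason we first treat smooth varieties, but allow the disc to have holes around the zeros of a function $b$.

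\subsection{Discs with holes in a smooth variety}

\begin{prop}\label{smooth}
Let $V\subset\PP^N_k$ be as in Section~\ref{s:witt}. There are a form $h$, not vanishing identically on $V$, and an integer $C\ge3$ with the following property. Let $g\in S^{N+1}$ be primitive, let $b\in S$ with $b(0)\neq0$, and let $\tau\ge1$ be an integer. If $t^\tau b\in(g)$ and $F(g)\equiv0\bmod t^{C\tau}$, then
\[
v(g(0))\le\lambda_h(g(0))+C\,v(b(0)).
\]
\end{prop}

\begin{proof}
Take $s,e,D,C_0$ from Section~\ref{s:witt} and put
\[
C_1=(s+2)(N+1)e+\deg D,\qquad C_2=(2s+2)(1+\deg D),\qquad C=3C_1+4C_0.
\]
Let $p_0,d_0$ be given by Theorem~\ref{zero} for $r=n+1$ and $\eps=1/(2C_0C_2)$.

Write $T=v(g(0))$ and $\beta=v(b(0))$, so that $T\le\tau+\beta$. We shall take $h$ divisible by $D$. So we need only consider triples $(g,b,\tau)$ with
\[
T\ge1,\qquad\beta<\tau,\qquad\lambda_D(g(0))\le T.
\]
For these triples $T<2\tau$. We claim that some nonzero polynomial $h_1(x_0,\dots,x_n)$ of degree at most $d_0$ satisfies
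\begin{equation}\label{linear}
v\big(h_1(t^{-T}\pi g(0))\big)\ge T-4C_0\beta
\end{equation}
for all of them. Since $g$ may be multiplied by any element of $k^\times$, each homogeneous component of $h_1$ then satisfies \eqref{linear} too. The product of $D$ with a nonzero component is the required form.

\emph{Step 1: reduction modulo $p$.} The conditions \eqref{linear} are linear in $h_1$. If the claim fails, finitely many triples already force $h_1=0$. For each of these write $t^\tau b=\sum u_ig_i$. Truncating $g$ and the $u_i$ at a high power of $t$, and redefining $b$ by this equation, we may assume that all are polynomials in $z$ and $t$.

Their coefficients lie in a finitely generated ring $R$ with $R_0\subset R\subset k$. Invert $p_0!$, a nonzero maximal minor of the linear system, and all nonzero coefficients of the polynomials $g$, $b$ and $D(g)$. Localize further so that $R$ is smooth over $\mathbb Z$. Then there is a homomorphism $R\to W(\kappa)$ with $p>p_0$. Reduction modulo $p$ preserves primitivity, $T$, $\beta$, $v(D(g(0)))$ and the rank of the system.

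Let $P$ and $Q$ be attached to this specialization by Propositions~\ref{siegel} and~\ref{PQ}. Let $L$ be the completed algebraic closure of $\kappa((t))$, and let $h_1$ be given by Theorem~\ref{zero} for $Q$. We obtain a contradiction by showing that $h_1$ satisfies the reduction of \eqref{linear} for each of our triples.

\emph{Step 2: an exact solution.} Let $U$ be the affinoid domain $v(z)\ge0$, $v(\bar b(z))\le\tau$ over $L$. It is the closed unit disc with finitely many open discs removed, and it contains $0$ and the Gauss point. Let $A^\circ$ be the ring of functions on $U$ bounded by one. The ring $\cW=\WW(A^\circ)$ is $[t]$-adically complete. As $A^\circ$ is a domain, an element $x\in\cW$ with $\bar x\ne0$ is not a zero divisor. We regard $g$ and $b$ as defined over $\cW$ through $z\mapsto[z]$ and $t\mapsto[t]$.

Since $\bar b$ divides $t^\tau$ in $A^\circ$, \eqref{divides} gives $[t]^{(s+2)\tau}\in(g)$. Hence $\gamma=[t]^{C_1\tau}$ is a linear combination of the $g_i^e$. It is thus the value at $g$ of an admissible polynomial, and $F(g)\equiv0\bmod\gamma^3$. Lemma~\ref{newton} gives $g'\in\hat V(\cW)$ with $g'\equiv g\bmod\gamma^2$. By Nakayama's lemma $(g')=(g)$. Moreover
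\begin{equation}\label{Dsize}
T\le v(D(\bar g'(0)))\le(1+\deg D)T,
\end{equation}
because this holds for $g$ and $(1+\deg D)T<2C_1\tau$.

\emph{Step 3: perturbation.} Put $\delta=t\,D(\bar g')^{2s+2}\in A^\circ$. By \eqref{divides}, $[\delta]$ is divisible by $[t]D(g')^2$. For $w\in\WW(L^\circ)^{n+1}$, add $[\delta]w$ to the first $n+1$ coordinates of $g'$. This changes the value of $D$ by a unit factor, so Lemma~\ref{newton} applies with $\Gamma=D$ and $\fa=[t]\cW$. We obtain $g_w\in\hat V(\cW)$ with
\[
\pi g_w=\pi g'+[\delta]w,\qquad g_w\equiv g'\bmod[t]D(g').
\]
Since $D(g')\in(g')$, we again have $(g_w)=(g)$. In particular, the coordinates of $g_w(0)$ generate the ideal $([t]^T)$. As $w$ varies, the points $\pi g_w(0)/[t]^T$ fill a ball $\cB$ with centre $\xi=\pi g'(0)/[t]^T$. Its depth is $\rho=v(\delta(0))-T$, and $0<\rho\le C_2T$ by \eqref{Dsize}.

\emph{Step 4: the maximum principle.} The function $\Phi=P(g_w)$ is analytic on $U$. By Proposition~\ref{PQ}(i), $v(\Phi)\ge-C_0M\,v(\bar g)$ at every Berkovich point of $U$. At the Gauss point, $v(\bar g)=0$. At the other points of the Shilov boundary, $v(\bar b)=\tau$, and so $v(\bar g)\le\tau+v(\bar b)=2v(\bar b)$. Therefore $\Phi\,\bar b^{\,2C_0M}$ is bounded by one on $U$. Evaluating at $0$ and using \eqref{homog}, we get
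\[
v\big(P(g_w(0)/[t]^T)\big)\ge M(T-2C_0\beta).
\]
By Proposition~\ref{PQ}(ii) and Theorem~\ref{zero},
\[
M(T-2C_0\beta)\le v_\cB(Q)\le\eps C_0M\big(C_2T+v(h_1(\bar\xi))\big)\le\tfrac12M\big(T+v(h_1(\bar\xi))\big).
\]
Thus $v(h_1(\bar\xi))\ge T-4C_0\beta$. Finally $\bar\xi\equiv t^{-T}\pi\bar g(0)\bmod t^T$, since $2C_1\tau\ge2T$. This is the reduction of \eqref{linear}.
\end{proof}

\subsection{Approximate division}
When an approximate disc is lifted to a resolution, its coordinates may acquire an approximate common factor. The next lemma lets us remove that factor at the price of a few holes.

\begin{lem}\label{division}
Let $q\in S$ be primitive with $q(0)\ne0$, let $\mathfrak q\subset S$ be an ideal containing $q$, and let $0\le\beta<\sigma$ be integers. Then one of the following holds:
\begin{itemize}
\item[(i)] there is $b\in S$ with $v(b(0))\le\beta$ and $b\,\mathfrak q\subset(q,t^\sigma)$;
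\item[(ii)] there is $q'\in S$ with $t^\sigma q'\in\mathfrak q$ and $v(q'(0))=v(q(0))-\beta-1$.
\end{itemize}
\end{lem}

\begin{proof}
The ring $S/(zq,t^\sigma)$ is an Artinian complete intersection, so each of its ideals equals its double annihilator. The annihilator of $z\mathfrak q$ consists of the classes of those $b$ with $b\,\mathfrak q\subset(q,t^\sigma)$. If (i) fails, all such $b$ lie in $(z,t^{\beta+1})$, and are therefore killed by $t^{\sigma-\beta-1}q$. Hence
\[
t^{\sigma-\beta-1}q=za+t^\sigma q'
\]
for some $a\in\mathfrak q$ and $q'\in S$. This gives (ii).
\end{proof}

\subsection{Singular varieties}

\begin{proof}[Proof of Theorem~\ref{formal}]
Choose a resolution $V\to Y$ with $V\subset\PP^N\times\PP^{N'}$, and use the Segre embedding. The inverse rational map has the form $\psi(x)=(x_i\phi_j(x))_{i,j}$. Here the $\phi_j$ are forms of one degree $d$, and $\phi_0$ does not vanish identically on $Y$. Let $h'$ and $C'$ be given by Proposition~\ref{smooth} for $V$, and put $h_1=\phi_0\cdot(h'\circ\psi)$. We show that $h=h_1^2$ works when $C$ is large.

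Put $T=v(g(0))\le\theta$, and suppose that $2\lambda_{h_1}(g(0))<T$. Then $v(\psi(g)(0))\le(d+2)T$. Divide $\psi(g)$ by a power of $t$ to obtain a primitive vector $G$. The exponent removed and $v(G(0))$ are both at most $(d+2)T$. Set
\[
\beta=\lfloor T/(2C')\rfloor,\qquad \tau_i=(C'+3)^i(d+3)\theta .
\]

A coordinate of $G$, divided by a power of $t$, gives a primitive $q_0$ with $t^{\tau_0}q_0\in(G)$ and $v(q_0(0))\le(d+2)T$. Suppose that we have a primitive $q_i$ with $t^{\tau_i}q_i\in(G)$ and $v(q_i(0))\le(d+2)T$. Apply Lemma~\ref{division} to $\mathfrak q=(q_i)+(G)$ and $\sigma=(C'+1)\tau_i$. In case (ii), write $q'=t^aq_{i+1}$ with $q_{i+1}$ primitive. Then $a\le\tau_i$, so $t^{\tau_{i+1}}q_{i+1}\in(G)$, and
\[
v(q_{i+1}(0))<v(q_i(0))-T/(2C').
\]
Hence case (i) occurs for some $i\le2C'(d+2)$.

For this $i$ write $q=q_i$ and $\tau=\tau_i$. The ratio $\tau/\theta$ is bounded in terms of $Y$. So, for $C$ large, the equations of $V$ vanish at $G$ modulo $t^{C'\tau}$. After dividing $b$ by a power of $t$, case (i) gives a primitive $b$ and a vector $G'$ over $S$ with
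\begin{equation}\label{bG}
bG\equiv qG'\pmod{t^{C'\tau}},\qquad v(b(0))\le\beta .
\end{equation}
Since $q$ can be cancelled modulo powers of $t$, the vector $G'$ is primitive and satisfies the equations of $V$ modulo $t^{C'\tau}$. If $\sum u_lG_l=t^\tau q$, then in the same way $\sum u_lG'_l=t^\tau b'$ with $b'\equiv b\bmod t^{(C'-1)\tau}$. Proposition~\ref{smooth} therefore gives
\begin{equation}\label{Gprime}
v(G'(0))\le\lambda_{h'}(G'(0))+T/2 .
\end{equation}

We have $v(b(0)G(0))\le\tau$. By \eqref{bG}, the projective points defined by $G(0)$ and $G'(0)$ agree modulo $t^\tau$. Also $\lambda_{h'}(G(0))\le\lambda_{h_1}(g(0))<T/2$. So the right side of \eqref{Gprime} is less than $T$.

On the other hand, write $t^\theta=\sum a_lg_l$. The identity $t^\theta G_{ij}=g_i\sum_la_lG_{lj}$ and \eqref{bG} give
\[
t^\theta G'_{ij}\equiv g_ic_j\pmod{t^{C'\tau}},\qquad c_j=\sum_la_lG'_{lj}.
\]
As $g$ is primitive, $t^\theta$ divides $c_j$. Hence $v(G'(0))\ge T$, which is a contradiction.
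\end{proof}

\section{From formal discs to discs over $K$}\label{s:K}

For a disc $f$ in $\PP^N_K$, put $\Theta(f)=\sup_aT(f,a)$. This is finite, because the coordinates of $g$ generate the unit ideal of $K\langle z\rangle$. Let $\eta_r$ be the Gauss point of radius $r$ about $0$. For a subvariety $Y\subset\PP^N_K$, put $\lambda_Y=\min_j\lambda_{F_j}$, where the $F_j$ are fixed forms over $K^\circ$ generating its ideal. Weil functions make sense at Berkovich points.

We use van der Put's corona theorem \cite[\S2]{vdP74} in the following form. If $g$ has norm one and $c\in K$ satisfies $v(c)>2\Theta(f)$, then $c=\sum u_ig_i$ with $u_i\in K^\circ\langle z\rangle$.

\begin{thm}\label{main}
Let $Y\subset\PP^N_K$ be an integral projective variety of general type. There are a form $h$ over $K^\circ$, not vanishing identically on $Y$, and a constant $C$ with the following property. Every disc $f$ in $\PP^N_K$ with
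\[
\lambda_Y(f(\eta_1))\ge C(1+\Theta(f))
\]
satisfies $T(f,a)\le\lambda_h(f(a))$ for all $a\in\DD(K)$.
\end{thm}

\begin{proof}
We may assume that $a=0$ and that $g$ has norm one. If $Y$ is a point, move it to $[1:0:\dots:0]$ by $\mathrm{GL}_{N+1}(K^\circ)$. For $C$ large, the hypothesis then forces $g_0$ to have no zero. So $|g_0|=1$ on $\DD$ and $T(f,0)=0$. From now on let $\dim Y>0$.

Since the residue characteristic is zero, the valuation is trivial on $k=\overline{\mathbb Q}\subset K$. Suppose first that $Y$ is defined over $k$. Changing generators changes $\lambda_Y$ by a bounded function, so we may take the $F_j$ over $k$. Let $h$ and $C'$ be given by Theorem~\ref{formal}, and put $C=3C'$.

If the conclusion fails, then $\Theta(f)>0$. Choose $c$ with $2\Theta(f)<v(c)\le3\Theta(f)$, apply the corona theorem, and truncate the power series. We find polynomials $g_i,u_i\in K^\circ[z]$ which satisfy, for the Gauss valuation,
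\[
v(g)=0,\quad v\Big(\sum u_ig_i-c\Big)>v(c)>0,\quad v(F_j(g))\ge C'v(c),\quad v(g(0))>\lambda_h(g(0)).
\]
For fixed degrees, the existence of such data is a first order statement about valued fields, with parameters in $k$. Algebraically closed non-trivially valued fields eliminate quantifiers \cite[Theorem~2.1.1]{HHM06}. So the same statement holds in the field of Puiseux series over $k$. After renaming a root of $t$, this contradicts Theorem~\ref{formal} with $\theta=v(c)$.

In general, $Y$ is defined over a subfield $k(B)\subset K$, where $B$ is a smooth projective variety over $k$. Replacing $B$ by a ramified cover, we may assume that it is of general type. The closure $\mathcal Y\subset\PP^N\times B$ of the model of $Y$ over $k(B)$ is then of general type, since Kodaira dimension is additive over a base of general type \cite{Vie83}.

The inclusion $k(B)\subset K$ defines a point $\zeta\in B(K)$, for which we choose projective coordinates of norm one. Under the Segre embedding, the disc $(f,\zeta)$ has the same functions $T$ and $\Theta$ as $f$, and $\lambda_{\mathcal Y}(\cdot,\zeta)\ge\lambda_Y-O(1)$. Apply the previous case to $\mathcal Y$ and specialize the resulting form at $\zeta$. It does not vanish identically on $Y$, because $\zeta$ is generic over $k$.
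\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
For a disc in $X$ we have $\lambda_X(f(\eta_1))=\infty$, so the inequality follows from Theorem~\ref{main}.

Let $x\ne y$ be points of $X(K)$ with $h(x)\neq0$, and put $\delta=\min(e^{-\lambda_h(x)},\|x,y\|)$. The function $\lambda_h$ is constant on the open chordal ball of radius $\delta$ about $x$. By \eqref{lip} and the ultrametric inequality, a chain from $x$ of length less than $\delta e^{-\lambda_h(x)}$ never leaves this ball. Hence $d_X(x,y)\ge\delta e^{-\lambda_h(x)}>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Put $X_0=X$. If $X_i$ is not empty, choose an irreducible component $Y_i$, and let $h_i$ be given by Theorem~\ref{main} for $Y_i$. Multiplying it by a suitable form over $K^\circ$, we may assume that $h_i$ vanishes on the other components. Put $X_{i+1}=X_i\cap\{h_i=0\}$. Then $X_l$ is empty for some $l$.

Let $\ell_i=\min_{j<i}\lambda_{h_j}$, with $\ell_0=\infty$. By the Nullstellensatz there is a constant $c$ such that, on $X^{\an}$,
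\begin{equation}\label{null}
\ell_l\le c,\qquad \ell_i\le c\,(1+\lambda_{Y_i}+\lambda_{h_i})\quad(0\le i<l).
\end{equation}

Let $f$ be a disc in $X$, and move its centre so that $T(f,0)\ge\Theta(f)-1$. The function $T(r)=\log(|g(\eta_r)|/|g(0)|)$ is continuous and non-decreasing, and tends to $0$ with $r$. For $r\in|K^\times|$ with $r\le1$, the restriction $f_r$ of $f$ to $|z|\le r$ has $\Theta(f_r)\le T(r)+1$. We prove by descending induction that there are constants $c_i$, independent of $f$, with the following property:
\[
(*_i)\qquad\text{if $T(1)>c_i$, then some such $r$ has $T(r)\le c_i$ and $\ell_i(f(\eta_r))\le c_i$.}
\]
For $i=l$ this follows from \eqref{null}, by taking $r$ small.

Assume $(*_{i+1})$ with constant $c'$. Suppose that $T(1)>2c'+2$, and take $r$ as in $(*_{i+1})$. If $\ell_i(f(\eta_r))\le c'$, we are done. Otherwise $\lambda_{h_i}(f(\eta_r))\le c'$. Choose $a\in K$ with $|a|\le r$ at which $g$ and $h_i(g)$ have the same norms as at $\eta_r$. Choose $r'\in|K^\times|$ with $2c'+1\le T(r')\le2c'+2$. Then
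\[
T(f_{r'},a)=T(r')-T(r)>c'\ge\lambda_{h_i}(f(a)).
\]
So $f_{r'}$ violates the hypothesis of Theorem~\ref{main} for $Y_i$. As $\Theta(f_{r'})\le2c'+3$, this bounds $\lambda_{Y_i}(f(\eta_{r'}))$ independently of $f$. The maximum principle also gives
\[
\lambda_{h_i}(f(\eta_{r'}))\le c'+(2c'+2)\deg h_i .
\]
Now \eqref{null} yields $(*_i)$. Since $\ell_0=\infty$, the statement $(*_0)$ says that $T(1)\le c_0$. Thus $\Theta(f)\le C$ with $C=c_0+1$.

Assertion (i) follows from \eqref{lip}. For (ii) we use the Montel theorem of \cite[Theorem~A]{RV21}: a sequence of analytic maps from an open disc to a closed polydisc has a subsequence converging pointwise to a continuous map. On each smaller disc, our maps lift to vectors $g$ with $e^{-C}\le|g|\le1$. A pointwise limit of such lifts avoids the origin, and so defines a continuous map to $X^{\an}$. A diagonal argument over the radii finishes the proof.
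\end{proof}

\begin{rmk}
The set $X\cap\{h=0\}$ in Theorem~\ref{A} is a hypersurface section, and is in general larger than necessary. One expects $X$ to be Kobayashi hyperbolic modulo the closure of the union of its subvarieties which are not of general type. Theorem~\ref{B} proves this when that union is empty. We have not proved it in general, because the induction requires the centre of the disc to be a point where $T(f,\cdot)$ is nearly maximal.
\end{rmk}

\end{document}
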